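\documentclass[12pt]{amsart}
\usepackage{amsthm, amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Pb}{\overline{\operatorname{Pic}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fS}{\mathfrak{S}}
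\newcommand{\fB}{\mathfrak{B}}

\theoremstyle{definition}
\newtheorem{dummy}{}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{example}[dummy]{Example}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{definition}[dummy]{Definition}
\newtheorem*{maintheorem}{Main Theorem (rough statement)}

\title{Double Hurwitz numbers via the universal Picard stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goulden, Jackson and Vakil conjectured an ELSV formula for one part double Hurwitz numbers on a compactification of the universal Picard variety. Bayer, Cavalieri, Johnson and Markwig conjectured an extension to all double Hurwitz numbers, in which the chambers of polynomiality are chambers of stability conditions. We prove a corrected form of these conjectures, for every genus and all ramification profiles. Each double Hurwitz number is an integral over a signed union of fine compactified Jacobians that depends only on its chamber. The formula lifts to an identity of cycles on the moduli space of curves. We also show that the original formula cannot hold on an irreducible compactification.

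The source of the formula is an index theorem: double Hurwitz numbers are the leading coefficients of the index of the Poincar\'e bundle on Picard stacks of large degree.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection{Double Hurwitz numbers and the Picard variety}

Let $\mu=(\mu_1,\dots,\mu_m)$ and $\nu=(\nu_1,\dots,\nu_n)$ be lists of positive integers with the same sum $d$. Throughout we write
$$N=m+n,\qquad r=2g-2+N,\qquad x=(\mu_1,\dots,\mu_m,-\nu_1,\dots,-\nu_n),$$
and we assume $r>0$. The \emph{double Hurwitz number} $H_g(\mu,\nu)$ is the automorphism weighted count of connected genus $g$ covers of $\proj^1$ with profiles $\mu$ and $\nu$ over $0$ and $\infty$, and with $r$ further simple branch points in fixed positions. The preimages of $0$ and $\infty$ are labeled.

Completing work in \cite{GJV, CJM}, Johnson \cite{Joh} showed that $H_g(\mu,\nu)$ is piecewise polynomial, with terms in degrees
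$$4g-3+N,\quad 4g-5+N,\quad\dots,\quad 2g-3+N.$$
The first of these is the dimension of the universal Picard variety over $\mathcal{M}_{g,N}$. The pattern had been predicted as the consequence of an intersection formula on that space, like the ELSV formula \cite{ELSV} for single Hurwitz numbers. The proof in \cite{Joh} is algebraic, and leaves open whether such a formula exists.

\subsubsection{}
Our main result, Theorem \ref{thm-main}, is such a formula. It holds in every genus and on every chamber. The spaces in it are compactified universal Jacobians, and the ramification vector $x$ is the stability parameter that selects them.

\subsubsection{}
Section \ref{sec-results} states the results and compares them with the conjectures and with earlier work, and Section \ref{sec-technique} outlines the proof. Section \ref{sec-picard} introduces the spaces and classes we need. Section \ref{sec-main} proves the main formula and works out examples. Section \ref{sec-consequences} deduces the consequences.

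\subsection{Statement of Results} \label{sec-results}

\subsubsection{The conjectures}

The hyperplanes $\sum_{i\in I}\mu_i=\sum_{j\in J}\nu_j$, for nonempty proper subsets $I\subset[m]$ and $J\subset [n]$, cut the cone of positive real $(\mu,\nu)$ with $|\mu|=|\nu|$ into open \emph{chambers} $\cc$. When $m=1$ there is only one.

For that case, Goulden, Jackson and Vakil \cite[Conjecture 3.5]{GJV} conjectured that
\begin{equation} \label{eq-GJV}
H_g((d),\nu)=r!\,d\int_{\Pb_{g,n}}\frac{1-\Lambda_2+\dots\pm\Lambda_{2g}}{\prod_j(1-\nu_j\psi_j)}
\end{equation}
for some compactification $\Pb_{g,n}$ of the universal Picard variety. The $\psi_j$ should extend the usual cotangent classes. The $\Lambda_{2j}$ should have degree $2j$, and $\Lambda_{2g}$ should push forward to the Hodge class $\lambda_g$.

Bayer, Cavalieri, Johnson and Markwig conjectured a formula of the same kind for all $(\mu,\nu)$; see \cite[Section 2.1]{Cav}. It should take place on a space of dimension $4g-3+N$ that is constant on each chamber, with $x$ acting as a stability condition.

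\subsubsection{The main theorem}

A fine compactified Jacobian is a smooth proper Deligne--Mumford stack $\pi:\Jb\to\Mb_{g,N}$ of dimension $4g-3+N$. It parameterizes stable curves $(C,p_1,\dots,p_N)$ with a stable rank one torsion-free sheaf $F$. Let $\xi_i$ be the first Chern class of the line $F|_{p_i}$, and put
\begin{equation} \label{eq-classes}
\Xi=\chi(F)+\sum_{i=1}^N x_i\xi_i,\qquad 1+\Lambda_2+\Lambda_4+\dots=\hat A(T_\pi).
\end{equation}
Here $T_\pi=T_{\Jb}-\pi^*T_{\Mb_{g,N}}$, and $\hat A$ is the multiplicative class of the series $(z/2)/\sinh(z/2)$. The class $\Xi$ is an integer plus a divisor class.

\begin{maintheorem}
For each chamber $\cc$ there is an explicit finite union $\Pb(\cc)$ of fine compactified Jacobians, each taken with a sign, such that for all $(\mu,\nu)$ in the closure of $\cc$,
\begin{equation*}
H_g(\mu,\nu)=(-1)^g\,r!\int_{\Pb(\cc)}\frac{1}{\prod_{i=1}^m(1-\mu_i\psi_i)}\sum_{j}\Lambda_{2j}\,\frac{\Xi^{2g+m-1-2j}}{(2g+m-1-2j)!}.
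\end{equation*}
\end{maintheorem}

One component of $\Pb(\cc)$ is the compactified Jacobian of degree $g-1$ whose stability condition is the canonical one, perturbed in the direction $x$. For $m=1$ it is the only component. The others are obtained by adding weights in $[0,1)$ at the points $p_1,\dots,p_m$; see Definition \ref{def-pic}.

The precise statement is an identity of cycles. If we push the integrand forward to $\Mb_{g,N}$, we obtain all of the \emph{Hurwitz cycles} $R_0,\dots,R_{r-1}$ defined by rubber maps to $\proj^1$. The first of these is the double ramification cycle $\DR_g(x)$, and the last has degree $H_g(\mu,\nu)/r!$.

\subsubsection{The index theorem}

Behind the signed union is a single space, which does not depend on $x$ at all. Let $\fP^k$ be the Artin stack of stable $N$-pointed genus $g$ curves with a rank one torsion-free sheaf $F$, such that $\chi(F)=k$ and every torsion-free quotient of $F$ has nonnegative Euler characteristic. It carries the Poincar\'e line bundle
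$$P(x)=\bigotimes_{i=1}^N (F|_{p_i})^{\otimes x_i}.$$

\begin{theorem} \label{thm-index}
Let $\pi:\fP^k\to\Mb_{g,N}$ be the projection. Then $R\pi_*P(x)$ is a perfect complex. For $k\geq 0$ the class $\ch_{g+t}R\pi_*P(x)$ is a polynomial in $k$ of degree at most $t$, and the coefficient of $k^t$ is $(-1)^{g+t}R_t/t!$. In particular,
$$\int_{\Mb_{g,N}}\ch R\pi_*P(x)=(-1)^{g+r-1}\frac{H_g(\mu,\nu)}{r!\,(r-1)!}\,k^{r-1}+\text{lower powers of }k.$$
\end{theorem}

\subsubsection{Polynomiality}

The main formula accounts for the walls, the top degree and the parity of double Hurwitz numbers in the predicted way, and it does the same for cycles.

\begin{corollary} \label{cor-poly}
On the closure of each chamber, $R_t$ is a polynomial in $x$ whose terms have degrees in $\{2g+t,\,2g+t-2,\dots\}$. The term of the main formula containing $\Lambda_{2j}$ is the homogeneous part of $H_g(\mu,\nu)$ of degree $4g-3+N-2j$. On each component of $\Pb(\cc)$ we have $\pi_*\Lambda_{2g}=\lambda_g$.
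\end{corollary}

\subsubsection{Comparison with the conjectures}

Our formula is not literally the conjectured one. The numerator involves the universal sheaf, through $\Xi$. The denominator involves only the parts of $\mu$. For $m\geq 2$ the space has several components, counted with signs. Some change is unavoidable:

\begin{proposition} \label{prop-nogo}
Equation (\ref{eq-GJV}) fails for $g=n=1$ on every irreducible Deligne--Mumford compactification of the universal Picard variety, for every extension of the line bundle defining $\psi_1$.
\end{proposition}

This does not rule out a virtual class with extra components, which \cite{GJV} allows. We also do not realize the $\Lambda_{2j}$ as Chern classes of a self-dual bundle, as \cite{GJV} suggests. Finally, the lower degree bound $2g-3+N$ is visible in our formula only for $m\leq 2$. In general we take it from \cite{Joh}.

\subsubsection{Previous results}

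Several intersection formulas for double Hurwitz numbers are known. Those of \cite{JPT, DL, BDKLM} use roots of line bundles, on spaces that change with $(\mu,\nu)$. Those of \cite{CM, CMR} integrate over the double ramification cycle or its logarithmic refinement. Graph sum formulas for rubber cycles appear in \cite{FWY, CH}. None of these obtains the chambers from a variation of stability, a problem posed again in \cite{BCM}. That the Oda--Seshadri stability arrangements occur in the tropical count was observed in \cite{CJM}.

The closest work is that of Bae, Molcho and Pixton \cite{BMP}. They use the Fourier transform to relate pushforwards of monomials in the $\xi_i$ to the double ramification formula. Our Proposition \ref{prop-DR} is a variant of their idea, and together with \cite{BSSZ} it already gives the numerical formula for $m=1$. The double ramification cycle has no walls, however. What is new here is the index theorem and the formula on the remaining chambers.

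\subsection{Technique of Proof} \label{sec-technique}

We compute the index of $P(x)$ on $\fP^k$ in two ways. Both use stratifications of Harder--Narasimhan type, whose strata consist of extensions of a sheaf on a subcurve $Y$ by a sheaf on its complement. Computing an index stratum by stratum is the nonabelian localization of Teleman--Woodward \cite{TW} and Halpern-Leistner \cite{HL}. Indices on stacks of line bundles over nodal curves were studied in \cite{FTT}. We prove the case of localization that we need.

The main observation is that a stratum contributes a sum over positive integers $w_a$ at the nodes where $Y$ meets its complement. The $w_a$ must balance the $x_i$ on $Y$, and each choice occurs with multiplicity $\prod w_a$. These are the multiplicities in the degeneration formula for covers.

In the first computation we choose stratifications for which no such $w_a$ exist. This reduces $\fP^k$ to compactified Jacobians, and it is where the chamber enters. In the second, we embed $\fP^{k-r}$ in $\fP^k$ by tensoring with the log canonical bundle. The strata of the complement give, to leading order in $k$, the cut-and-join recursion.

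\section{The universal Picard stack} \label{sec-picard}

We work over $\C$, with rational cohomology. A class in $H^{2i}$ is said to have degree $i$.

\subsection{Sheaves and their index}

\subsubsection{}
We will need disconnected curves. A \emph{type} $\tau$ is a finite list of genera with nonempty sets of markings, each pair being stable, and $\Mb_\tau$ is the corresponding product of moduli spaces. We set $g(\tau)=1-\chi(\mathcal{O}_C)$. The line bundle $\LL_i$ is the cotangent line at $p_i$, and $\psi_i=c_1(\LL_i)$.

A \emph{subcurve} $W\subset C$ is a possibly empty union of irreducible components. Intersections and complements of subcurves are taken as sets of components. Let $r(W)$ be the degree on $W$ of $\omega_{\log}=\omega_C(\sum p_i)$. It is positive if $W\neq\emptyset$, and we write $r(\tau)=r(C)$. For a vector $y$ indexed by some of the markings, let $y(W)=\sum_{p_i\in W}y_i$. A \emph{polarization} is a function of the form $\rho(W)=y(W)+b\,r(W)$, with $y$ and $b$ real.

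\subsubsection{}
Let $\pi:\fT_\tau\to\Mb_\tau$ be the stack of pairs $(C,F)$, with $F$ torsion-free of rank one on every component. It is a smooth algebraic stack of dimension $4g(\tau)-4+N$, where $N$ is the number of markings. The sheaves that are not locally free have codimension two. Both facts come from the local deformation theory \cite{Fa, CKV}: a node at which $F$ is not free has two deformation parameters, whose product smooths the node.

\begin{definition}
Let $\fU\subset\fT_\tau$ be an open substack of finite type and let $x\in\Z^N$. We say that the \emph{index exists} if $R\pi_*(P(x)|_{\fU})$ is bounded with coherent cohomology. We then set
$$\ind(\fU,x)=\ch R\pi_*(P(x)|_\fU)\in H^*(\Mb_\tau).$$
\end{definition}

Call $x$ \emph{balanced} if it sums to zero on each connected component. Otherwise $R\pi_*P(x)=0$, because rescaling $F$ on some connected component acts nontrivially on $P(x)$. The index of a product of open substacks is the exterior product of the indices.

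We have $\mathcal{O}(p_i)|_{p_i}=\LL_i^{-1}$, while $\omega_{\log}$ is trivial along every marking. Hence the images of $\fU$ under twisting satisfy
\begin{equation} \label{eq-twist}
\ind(\fU\otimes\mathcal{O}(p_i),x)=e^{-x_i\psi_i}\ind(\fU,x),\qquad \ind(\fU\otimes\omega_{\log},x)=\ind(\fU,x).
\end{equation}

\subsubsection{} \label{sec-special}
Let $F_W$ be the restriction of $F$ to $W$ modulo torsion, and let $\chi_F(W)=\chi(F_W)$. The $F_W$ are exactly the torsion-free quotients of $F$. The number $\chi_F(W)$ is the sum of its values on the components of $W$, minus the number of nodes joining two different components of $W$ at which $F$ is free. It is therefore submodular:
\begin{equation} \label{eq-submodular}
\chi_F(W\cup W')+\chi_F(W\cap W')\leq\chi_F(W)+\chi_F(W').
\end{equation}

Consider a family over a discrete valuation ring, and a subcurve $W$ of the generic fiber with limit $W_0$. The flat limit of the quotient $F_W$ surjects onto $(F_0)_{W_0}$ with kernel of finite length. So $\chi_{F_0}(W_0)\leq\chi_F(W)$, with equality exactly when the flat limit is $(F_0)_{W_0}$. In particular, lower bounds on $\chi_F-\rho$ are open conditions. Thus
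$$\fP^k_\tau=\{\chi(F)=k,\ \chi_F(W)\geq 0\text{ for all }W\}$$
is open in $\fT_\tau$. It is of finite type, since the multidegrees are bounded.

\subsection{The space $\Pb(\cc)$}

In this subsection the curves are connected.

\subsubsection{}
Consider vectors $\kappa\in\R^m_{\geq 0}$ with integer sum $|\kappa|$, viewed as weights at $p_1,\dots,p_m$. The hyperplanes
$$\sum_{i\in I}\kappa_i=a,\qquad \emptyset\neq I\subset[m],\quad a\in\Z,$$
divide this set into relatively open polytopes of various dimensions, which we call \emph{cells}. We write $|\sigma|$ for the value of $|\kappa|$ on the cell $\sigma$. The cells with $|\sigma|=k$ subdivide a closed simplex. The stack of $\kappa$-semistable sheaves,
$$\fM(\sigma)=\{\chi(F)=|\kappa|,\ \chi_F(W)\geq\kappa(W)\text{ for all }W\}\subset\fP^{|\sigma|},$$
depends only on the cell $\sigma$ containing $\kappa$.

\subsubsection{}
Fix a chamber $\cc$, and let $y=(\mu',-\nu')$ for any $(\mu',\nu')\in\cc$. Call a proper subcurve $W$ \emph{positive} if $y(W)>0$ or if $W$ contains all of the markings. This notion depends only on $\cc$. If $(\mu,\nu)$ lies in the closure of $\cc$, then $x(W)\geq 0$ for all positive $W$. Set
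$$\fJ(\sigma,\cc)=\{F\in\fM(\sigma)\ :\ \chi_F(W)>\kappa(W)\text{ for all positive }W\}.$$

Let $\delta(W)=r-r(W)$ if $p_1\in W$, and $\delta(W)=-r(W)$ otherwise. For small $\epsilon>0$, the stack $\fJ(\sigma,\cc)$ is defined by $\chi(F)=|\sigma|$ and $\chi_F\geq\rho$, where
\begin{equation} \label{eq-rho}
\rho=\kappa+\epsilon y+\epsilon^2\delta.
\end{equation}
This $\rho$ takes no integer values on nonempty proper subcurves. So $\rho+\frac12\deg\omega_C$ is a nondegenerate stability condition in the sense of Kass and Pagani. Trivializing $F|_{p_1}$ gives $\fJ(\sigma,\cc)=\Jb(\sigma,\cc)\times B\C^*$. By \cite[Corollary 4.4]{KP} (see also \cite{Es, Me}), $\Jb(\sigma,\cc)$ is a smooth Deligne--Mumford stack, and its map to $\Mb_{g,N}$ is representable, proper and flat, of relative dimension $g$.

\begin{definition} \label{def-pic}
Let $\Sigma_m$ be the finite set of cells contained in $[0,1)^m$. We define
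$$\Pb(\cc)=\coprod_{\sigma\in\Sigma_m}\Jb(\sigma,\cc),\qquad [\Pb(\cc)]=\sum_{\sigma\in\Sigma_m}(-1)^{m-1-\dim\sigma}[\Jb(\sigma,\cc)].$$
\end{definition}

For example, $\Sigma_1$ consists of the origin, and $\Sigma_2$ of the origin and an open segment.

\subsubsection{}
On the locus of line bundles, $T_\pi$ is the pullback of the dual Hodge bundle. The complement of this locus has codimension two, so $c_1(T_\pi)=-\lambda_1$. The Todd class is $e^{c_1/2}\hat A$, so for balanced $x$ Grothendieck--Riemann--Roch gives
\begin{equation} \label{eq-GRR}
\ind(\fJ(\sigma,\cc),x)=e^{-\lambda_1/2}\,\pi_*\left(\hat A(T_\pi)\,e^{\sum x_i\xi_i}\right).
\end{equation}

\subsection{Hurwitz cycles} \label{sec-cycles}

\subsubsection{}
A \emph{splitting} $\gamma$ of $\tau$ records the topology of a decomposition $C=Y\cup Z$ into complementary subcurves. It consists of two types $\tau_Y$ and $\tau_Z$, which share out the markings of $\tau$ and each have $\ell=\ell(\gamma)$ new markings, glued in pairs. There is a gluing map
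$$\gl:\Mb_{\tau_Y}\times\Mb_{\tau_Z}\to\Mb_\tau.$$
The quotients of these products by $\Aut\gamma$ parameterize pairs $(C,Y)$, and are finite and unramified over $\Mb_\tau$. We allow $Y$ or $Z$ to be empty, and write $\sum'$ for a sum over splittings in which neither is. Note that
\begin{equation} \label{eq-genus}
g(\tau)=g(\tau_Y)+g(\tau_Z)+\ell-1.
\end{equation}

Given $w\in\Z_{>0}^\ell$, extend $x$ by $w$ at the new markings of $Y$ and by $-w$ at those of $Z$. We call the result $x^w=(x^w_Y,x^w_Z)$.

\subsubsection{}
Let $x$ be balanced, with nonzero entries. Consider the space of rubber stable maps to $\proj^1$ \cite{Li, GV} with domain of type $\tau$, with the positive entries of $x$ as profile over $0$ and the negative entries as profile over $\infty$. Let $\Psi$ be the cotangent class of the target at $0$. The \emph{Hurwitz cycle} $R_t(\tau,x)$ is the pushforward to $\Mb_\tau$ of $\Psi^t$ times the virtual class. It has degree $g(\tau)+t$. We set it to zero if $x$ is not balanced.

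We use three standard facts.
\begin{enumerate}
\item[(R1)] $R_0=\DR_g(x)$ if $\tau$ is connected, and $R_0=0$ otherwise.
\item[(R2)] For $t\geq1$,
$$r(\tau)R_t(\tau,x)={\sum_\gamma}'\sum_w\frac{r(\tau_Y)\prod w_a}{|\Aut\gamma|}\,\gl_*\big(R_0(\tau_Y,x_Y^w)\boxtimes R_{t-1}(\tau_Z,x_Z^w)\big).$$
\item[(R3)] If $\tau$ is connected, then $\int R_{r-1}=H_g(\mu,\nu)/r!$.
\end{enumerate}

The vanishing in (R1) is proved in \cite[Section 2.2]{BSSZ}, which also contains the ingredients of (R2). Namely, on the Losev--Manin space of targets, $r\Psi$ is the sum of the boundary divisors, each weighted by the number of branch points on the side of $\infty$. Li's degeneration formula \cite{Li}, which allows disconnected domains, evaluates these divisors. The multiplicity of an unbranched cylinder cancels against its automorphisms.

When $t=r(\tau)-1$, only terms with $r(\tau_Y)=1$ survive in (R2), for dimension reasons. Then $Y$ is a three-pointed sphere, and (R2) is the cut-and-join equation. This proves (R3). A reader interested only in Hurwitz numbers may therefore take (R1) and (R2) as the definition of $R_t$.

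\subsection{The double ramification cycle as an index}

\begin{proposition} \label{prop-DR}
Let $x\in\Z^N$ have sum zero. Then $\ind(\fJ(\sigma,\cc),x)$ vanishes in degrees less than $g$. Its part of degree $g$ is $(-1)^g\DR_g(x)$ if $x\neq0$, and $\lambda_g$ if $x=0$.
\end{proposition}

Let $G\to\Mb_{g,N}$ be the semiabelian scheme of line bundles of multidegree zero, with zero section $o$. We use two results.
\begin{itemize}
\item (Arinkin \cite{Ar}.) Take a family of integral curves of arithmetic genus $g$ with planar singularities. The derived pushforward of the Poincar\'e bundle from $G\times\Jb$ to $G$ is a line bundle on the zero section, placed in cohomological degree $g$.
\item (Holmes--Kass--Pagani \cite[Section 3]{HKP}.) Let $\Gamma\subset G$ be the closure of the section $\mathcal{O}(-\sum x_ip_i)$ over $\mathcal{M}_{g,N}$. For $x\neq 0$ we have $o^*[\Gamma]=\DR_g(-x)=\DR_g(x)$.
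\end{itemize}

\begin{proof}
Write $\Jb=\Jb(\sigma,\cc)$ and $D=\sum x_ip_i$. On $G\times_{\Mb_{g,N}}\Jb$ consider the line bundle
$$\mathcal{P}_{(M,F)}=\det R\Gamma(F\otimes M(D))\otimes\det R\Gamma(F)^{-1}.$$
Its derived pushforward $K$ to $G$ is perfect and commutes with base change. Along $o$, the bundle $\mathcal{P}$ is $P(x)$ times powers of the $\LL_i$. So the index is $o^*\ch(K)$ times a class with constant term $1$.

Over irreducible curves, $\mathcal{P}$ is the Poincar\'e bundle translated by $\mathcal{O}(D)$, up to a line bundle from $G$. There $K$ is a line bundle on $\Gamma$, in cohomological degree $g$. We claim that the part of the support of $K$ lying over reducible curves has codimension greater than $g$. Granting this, $\ch(K)=(-1)^g[\Gamma]$ plus terms of higher degree, and the proposition follows. For $x=0$ we use that $o^*[\Gamma]=(-1)^g\lambda_g$, by the self-intersection formula.

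To prove the claim we adapt an argument of \cite{Ar}. Fix a curve $C$ and $M\in G_C$, and write $M(D)=\mathcal{O}(\sum n_az_a)$ with the $z_a$ smooth points. The restriction of $\mathcal{P}$ to $\{M\}\times\Jb_C$ is then $\mathcal{P}_M=\bigotimes(F|_{z_a})^{n_a}$. Its pullback under the action map $G_C\times\Jb_C\to\Jb_C$ is $T_M\boxtimes\mathcal{P}_M$, where $T_M$ has fiber $\bigotimes(L|_{z_a})^{n_a}$ at $L\in G_C$. Since $(L,F)\mapsto(L,L\otimes F)$ is an automorphism over $G_C$, we get
$$T_M\otimes H^i(\mathcal{P}_M)\cong\mathcal{O}_{G_C}\otimes H^i(\mathcal{P}_M).$$
Taking determinants, $T_M$ is torsion whenever $M$ lies in the support of $K$.

Let $A$ be the Jacobian of the normalization of $C$, so that $G_C$ is a torus bundle over $A$. The bundle $T_M\otimes T_{M'}^{-1}$ is pulled back from the element of $\Pic^0(A)\cong A$ given by the image of $M\otimes M'^{-1}$. The kernel of $\Pic(A)\to\Pic(G_C)$ is finitely generated. Hence the support of $K$ in $G_C$ has countable image in $A$, and so has codimension at least $\dim A$.

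If $C$ has $\ell$ nodes and $v$ components, then $\dim A=g-\ell+v-1$, and such curves have codimension $\ell$. The total codimension is at least $g+v-1$, which proves the claim.
\end{proof}

\section{The main formula} \label{sec-main}

\subsection{Localization}

\subsubsection{}
Fix a type $\tau$ and a polarization $\rho$. By (\ref{eq-submodular}), the subcurves minimizing $f=\chi_F-\rho$ are closed under intersection. Let $Y(F)$ be the smallest one.

Any subcurve $Y$, with complement $Z$, gives an exact sequence
$$0\to S\to F\to Q\to 0,$$
where $Q=F_Y$ and $S$ is torsion-free of rank one on $Z$. We have $\chi_Q(W)=\chi_F(W)$ for $W\subset Y$, and $\chi_S(W)=\chi_F(Y\cup W)-\chi_F(Y)$ for $W\subset Z$. Consequently
\begin{equation} \label{eq-gr}
\chi_{Q\oplus S}(W)=\chi_F(W\cap Y)+\chi_F(W\cup Y)-\chi_F(Y).
\end{equation}
When $Y=Y(F)$ we write $\gr F=Q\oplus S$.

\begin{lemma} \label{lem-HN}
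We have $Y=Y(F)$ if and only if
\begin{enumerate}
\item[(a)] $\chi_Q(W)-\rho(W)>\chi(Q)-\rho(Y)$ for all $W\subsetneq Y$, and
\item[(b)] $\chi_S(W)\geq\rho(W)$ for all $W\subset Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions say that $f(W)>f(Y)$ for $W\subsetneq Y$ and $f(W)\geq f(Y)$ for $W\supset Y$, so they are necessary. If they hold, then for any $W$
$$f(W)\geq f(W\cap Y)+f(W\cup Y)-f(Y)\geq f(Y),$$
and equality forces $W\supset Y$.
\end{proof}

\subsubsection{}
Let $\fU\subset\fT_\tau$ be open and of finite type. For a splitting $\gamma$, let $\fU_\gamma\subset\fT_{\tau_Y}\times\fT_{\tau_Z}$ be the open substack of pairs $(Q,S)$ that satisfy (a) and (b) and have $Q\oplus S\in\fU$.

\begin{proposition} \label{prop-loc}
Suppose that $\gr F\in\fU$ for all $F\in\fU$. Then
\begin{equation} \label{eq-loc}
\ind(\fU,x)=\sum_\gamma\frac{(-1)^{\ell(\gamma)}}{|\Aut\gamma|}\sum_{w}\gl_*\big(u_w\cdot\ind(\fU_\gamma,x^w)\big).
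\end{equation}
The inner sum is over $w\in\Z^\ell_{>0}$ with $x(Y)+\sum w_a=0$. The class $u_w$ is a power series in the $\psi$ classes at the new markings. It depends only on $w$, and its constant term is $\prod w_a$.

If the indices on the right exist, then so does the one on the left. The same holds with the roles of the left side and the term $Y=C$ exchanged.
\end{proposition}

In particular, \emph{a splitting with $\ell>0$ and $x(Y)\geq0$ contributes nothing}.

\begin{proof}
\emph{The strata.} At the $a$th node of $\gamma$, let $Q_a$ and $S_a$ be the fibers of $Q$ and $S$, and let $\LL_{Y,a}$ and $\LL_{Z,a}$ be the cotangent lines of the two branches. There are no nonzero maps between $Q$ and $S$. The periodic free resolution of a branch of a node gives
\begin{align*}
V=\Ext^1(Q,S)&=\bigoplus_a Q_a^{-1}\otimes S_a\otimes\LL_{Z,a}^{-1},\\
V'=\Ext^1(S,Q)&=\bigoplus_a Q_a\otimes S_a^{-1}\otimes\LL_{Y,a}^{-1},
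\end{align*}
compatibly with base change. So the total space of $V$ over $\fU_\gamma$ is the stack of extensions of $Q$ by $S$. Let $\fS_\gamma$ be its quotient by $\Aut\gamma$, which is smooth.

Every extension specializes to $Q\oplus S$ and $\fU$ is open, so $\fS_\gamma$ maps to $\fU$. By Lemma \ref{lem-HN} and the hypothesis, each geometric fiber of $\coprod\fS_\gamma\to\fU$ is a single point. The map is unramified, because the stack of pairs $(C,Y)$ is unramified over $\Mb_\tau$ and $\operatorname{Hom}(S,Q)=0$. It is therefore a monomorphism.

Give the pairs $h(F)=\big(f(Y(F)),\,r(Y(F))\big)$ the lexicographic order. The function $h$ is constructible and takes finitely many values on $\fU$. Let $F$ specialize to $F_0$, and let $Y_0$ be the limit of $Y(F)$. By Section \ref{sec-special}, the minimum of $f$ cannot increase. If it is unchanged, then $Y_0$ is a minimizer, so $Y(F_0)\subset Y_0$. Thus $h(F_0)\leq h(F)$. If equality holds, then $Y(F_0)=Y_0$ and the flat limit of $Q$ is $(F_0)_{Y_0}$, so the family lifts to $\fS_\gamma$.

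It follows that each locus $\{h\geq c\}$ is open. By the valuative criterion, the components of the $\fS_\gamma$ with $h=c$ are proper over this locus. They are therefore disjoint closed substacks of it, with complement $\{h>c\}$.

\emph{The normal bundle.} By (\ref{eq-genus}), $\dim\fU_\gamma=\dim\fU-2\ell$. So the normal bundle $\mathcal{N}$ of $\fS_\gamma$ has rank $\ell$. Let $\C^*$ act on $Q\oplus S$ by rescaling $Q$. The tangent space of $\fS_\gamma$ at this point has weights $0$ and $-1$. The tangent space of $\fU$ contains $V'$, which has rank $\ell$ and weight $1$. Hence $\mathcal{N}$ restricts to $V'$ on the zero section of $V$.

\emph{The contribution of a stratum.} The local cohomology triangles give $R\pi_*P(x)$ a finite filtration. Its pieces are the pushforwards of the local cohomology of $P(x)$ along the strata. Along $\fS_\gamma$ this local cohomology is concentrated in cohomological degree $\ell$. It has an increasing exhaustive filtration with quotients
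$$P(x)\otimes\det\mathcal{N}\otimes\Sym^j\mathcal{N},\qquad j\geq0.$$
Push these forward along the vector bundle $V$, and filter by powers of the ideal of the zero section. We obtain the bundles
\begin{equation} \label{eq-pieces}
P(x)\otimes\Sym^iV^\vee\otimes\det V'\otimes\Sym^jV',\qquad i,j\geq0,
\end{equation}
on $\fU_\gamma$. Rescaling $Q$ acts on (\ref{eq-pieces}) with weight $x(Y)+i+j+\ell$. Only weight zero survives the pushforward to $\Mb_{\tau_Y}\times\Mb_{\tau_Z}$, so only finitely many steps of either filtration contribute.

Decompose (\ref{eq-pieces}) into line bundles, with exponents $i_a$ and $j_a$ at the $a$th node, and put $w_a=i_a+j_a+1$. The corresponding summand is
$$P(x^w)\otimes\bigotimes_a\LL_{Z,a}^{i_a}\otimes\LL_{Y,a}^{-j_a-1}.$$
It has weight zero exactly when $x(Y)+\sum w_a=0$, and each $w$ arises from $\prod w_a$ summands. Grothendieck--Riemann--Roch for the gluing map now gives (\ref{eq-loc}). The class $u_w$ is the inverse Todd class of the normal bundle of $\gl$, multiplied by
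$$\prod_a\ \sum_{i+j=w_a-1}e^{i\psi_{Z,a}-(j+1)\psi_{Y,a}}.$$
The claims about existence follow from the finite filtration.
\end{proof}

\subsection{Reduction to compactified Jacobians}

\begin{proposition} \label{prop-cells}
Let $\tau$ be connected, and let $(\mu,\nu)$ lie in the closure of $\cc$. For every $k\geq0$ the index of $\fP^k$ exists, and
$$\ind(\fP^k,x)=\sum_{|\sigma|=k}(-1)^{\dim\sigma}\ind(\fJ(\sigma,\cc),x).$$
\end{proposition}

\begin{proof}
We will twice use the following consequence of (\ref{eq-gr}). If $F\in\fM(\sigma)$ and $\chi_F(Y)=\kappa(Y)$ for some $\kappa\in\sigma$, then $Q\oplus S\in\fM(\sigma)$.

\emph{Step 1: $\fM(\sigma)$ and $\fJ(\sigma,\cc)$ have the same index.} Use the polarization (\ref{eq-rho}). For $F\in\fM(\sigma)$, the subcurve $Y=Y(F)$ has $f(Y)\leq f(\emptyset)=0$. Since $\epsilon$ is small, $\chi_F(Y)=\kappa(Y)$. So Proposition \ref{prop-loc} applies to $\fM(\sigma)$. The term $Y=\emptyset$ is the index of $\fJ(\sigma,\cc)$, which exists by properness. If $Y\neq\emptyset$ then $f(Y)<0$, so $Y$ is a positive subcurve. Then $\ell>0$ and $x(Y)\geq0$, and there is no contribution.

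\emph{Step 2: inclusion and exclusion.} Let $\fV\subset\fP^k$ be the union of the $\fM(\sigma)$ with $|\sigma|=k$, and let $\iota_\sigma:\fM(\sigma)\to\fV$ be the inclusions. If $\sigma'$ is a face of $\sigma$, then $\fM(\sigma)\subset\fM(\sigma')$. The cellular boundary maps therefore define a complex of sheaves
$$\cdots\to\bigoplus_{\dim\sigma=1}\iota_{\sigma!}\Z\to\bigoplus_{\dim\sigma=0}\iota_{\sigma!}\Z\to\Z_{\fV}\to0.$$
Its stalk at $F$ is the augmented cellular chain complex of the set of $\kappa$ for which $F$ is semistable. This set is a nonempty compact convex polytope, so the complex is exact. Applying $R\mathcal{H}om(-,P(x))$ and then $R\pi_*$ gives
$$\ind(\fV,x)=\sum_{|\sigma|=k}(-1)^{\dim\sigma}\ind(\fM(\sigma),x).$$

\emph{Step 3: $\fP^k$ and $\fV$ have the same index.} Now let $\rho(W)$ be $k+1$ times the number of the points $p_1,\dots,p_m$ lying on $W$. Let $F\in\fP^k$. If $W$ misses one of these points, then
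$$f(W)\geq-(m-1)(k+1)>f(C).$$
So $Y=Y(F)$ contains all of them, and $x(Y)\geq0$.

Condition (b) shows that $\gr F\in\fP^k$. If $F\in\fM(\sigma)$, then $\chi_F(Y)\geq\kappa(Y)=k$, while $f(Y)\leq f(C)$ gives $\chi_F(Y)\leq k$. So $\gr F\in\fM(\sigma)$. Thus Proposition \ref{prop-loc} applies to both $\fP^k$ and $\fV$, and in each case only $Y=C$ contributes. It remains to show that every $F\in\fP^k$ with $Y(F)=C$ lies in $\fV$.

For $I\subset[m]$, let $b(I)$ be the minimum of $\chi_F(W)$ over subcurves containing $p_i$ for all $i\in I$. This function is nondecreasing and submodular. We have $b(\emptyset)=0$, and $b([m])=k$ because $Y(F)=C$. Following Edmonds' greedy algorithm \cite{Ed}, put $\kappa_i=b([i])-b([i-1])\geq0$, so that $|\kappa|=k$. For $i\in I$, submodularity gives
$$\kappa_i\leq b(I\cap[i])-b(I\cap[i-1]).$$
Summing, we get $\sum_{i\in I}\kappa_i\leq b(I)$. Hence $F$ is $\kappa$-semistable.
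\end{proof}

\subsubsection{}
For any type $\tau$ and any $x$ with nonzero entries, define
$$G_\tau(q)=\sum_{k\geq0}q^k\ind(\fP^k_\tau,x).$$
This is the exterior product of the series of the connected components, so all of these indices exist.

Let $\tau$ be connected. Every cell is uniquely a translate of a cell in $\Sigma_m$ by a vector in $\Z^m_{\geq0}$. Adding $1$ to $\kappa_i$ replaces $\fJ(\sigma,\cc)$ by its twist by $\mathcal{O}(p_i)$. So Proposition \ref{prop-cells} and (\ref{eq-twist}) give
\begin{equation} \label{eq-first}
G_\tau(q)=\frac{\sum_{\sigma\in\Sigma_m}(-1)^{\dim\sigma}q^{|\sigma|}\ind(\fJ(\sigma,\cc),x)}{\prod_{i=1}^m(1-qe^{-\mu_i\psi_i})}.
\end{equation}
The $\psi_i$ are nilpotent, so this is a rational function of $q$ whose only pole is at $q=1$.

\subsection{The recursion}

\subsubsection{}
We now compute $G_\tau$ a second time, using the polarization $\rho(W)=r(W)$. Here $\tau$ is any type, $x$ is balanced with nonzero entries, and we abbreviate $g=g(\tau)$ and $r=r(\tau)$.

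Let $\fB^a_\tau\subset\fP^a_\tau$ be the open substack where $Y(F)=C$. It is empty unless $0\leq a<r$. A sheaf lies in $\coprod_a\fB^a_\tau$ exactly when its restriction to each connected component does.

Condition (b) says that $S$ is the twist by $\omega_{\log}$ of a sheaf in some $\fP^b_{\tau_Z}$. In particular $\fP^k_\tau$ is closed under $\gr$, and
$$(\fP^k_\tau)_\gamma=\coprod_{a+b+r(\tau_Z)=k}\fB^a_{\tau_Y}\times\big(\fP^b_{\tau_Z}\otimes\omega_{\log}\big).$$
By Proposition \ref{prop-loc} and induction on $r$, the index of each $\fB^a_\tau$ exists. Put
$$B_\tau(q)=\sum_{a=0}^{r-1}q^a\ind(\fB^a_\tau,x).$$
By (\ref{eq-twist}), the term $Y=\emptyset$ in (\ref{eq-loc}) contributes $q^rG_\tau$. Moving it to the left, we obtain
\begin{equation} \label{eq-second}
(1-q^r)G_\tau=B_\tau+{\sum_\gamma}'\sum_w\frac{(-1)^\ell q^{r(\tau_Z)}}{|\Aut\gamma|}\gl_*\big(u_w\cdot B_{\tau_Y}\boxtimes G_{\tau_Z}\big).
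\end{equation}
The series in the sum are taken with the vectors $x^w_Y$ and $x_Z^w$, and only balanced ones contribute.

\begin{lemma} \label{lem-B}
The coefficients of $B_\tau$ vanish in degrees less than $g$. The part of $B_\tau(1)$ of degree $g$ is $(-1)^g\,r\,R_0(\tau,x)$.
\end{lemma}

\begin{proof}
Suppose first that $\tau$ is connected. A simplex has Euler characteristic one, so by Propositions \ref{prop-DR} and \ref{prop-cells} every coefficient of $G_\tau$ is $(-1)^g\DR_g(x)$ plus terms of higher degree. We show by induction on $r$ that the same holds for each of the $r$ coefficients of $B_\tau$.

Take the coefficient of $q^a$ in (\ref{eq-second}), with $a<r$. In a term of the sum, $Y$ and $Z$ have $v\geq2$ connected components in total, and their genera add up to $g-\ell+v-1$. The factor from each component vanishes in degrees below its genus, and $\gl_*$ raises degree by $\ell$. So the term has degree at least $g+v-1>g$, as required.

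If $\tau$ has $c\geq2$ connected components, then $B_\tau$ is an exterior product. It vanishes in degrees less than the sum of the genera, which is $g+c-1>g$. This agrees with (R1).
\end{proof}

\subsubsection{}
Substitute $q=e^{-s}$, so that $G_\tau$ becomes an element of $H^*(\Mb_\tau)((s))$. Give $s$ degree one, and call the resulting grading the \emph{total degree}.

\begin{proposition} \label{prop-leading}
The series $G_\tau(e^{-s})$ has no terms of total degree less than $g-1$. Its part of total degree $g-1$ is
$$(-1)^g\sum_{t\geq0}(-1)^tR_t(\tau,x)\,s^{-t-1}.$$
\end{proposition}

\begin{proof}
We use induction on $r$. By Lemma \ref{lem-B}, the inductive hypothesis and (\ref{eq-genus}), the right side of (\ref{eq-second}) has no terms of total degree less than $g$. In total degree $g$ we may replace $u_w$ by $\prod w_a$, the factor $q^{r(\tau_Z)}$ by $1$, and each $B$ by its value at $q=1$. The signs in the sum combine to $(-1)^{\ell+g(\tau_Y)+g(\tau_Z)}=(-1)^{g+1}$. So the part of total degree $g$ is $(-1)^g$ times
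$$rR_0+\sum_{t\geq0}(-1)^{t+1}s^{-t-1}{\sum_\gamma}'\sum_w\frac{r(\tau_Y)\prod w_a}{|\Aut\gamma|}\gl_*\big(R_0(\tau_Y,x_Y^w)\boxtimes R_t(\tau_Z,x^w_Z)\big).$$
By (R2), this equals $r\sum_{t\geq0}(-1)^tR_ts^{-t}$. Now divide by $1-q^r=rs\,(1+O(s))$.
\end{proof}

\subsection{Comparing the two computations}

\begin{proof}[Proof of Theorem \ref{thm-index}]
The index exists by Proposition \ref{prop-cells}. Since $|\sigma|\leq m-1$ for $\sigma\in\Sigma_m$, the rational function (\ref{eq-first}) vanishes at $q=\infty$. Its only pole is at $q=1$, so its coefficients are polynomial in $k$ for all $k\geq0$. We have $\sum_kk^te^{-ks}=t!\,s^{-t-1}+O(1)$, so Proposition \ref{prop-leading} gives the degree bound and the coefficient of $k^t$. The last statement follows from (R3).
\end{proof}

\begin{theorem} \label{thm-main}
Let $(\mu,\nu)$ be lists of positive integers lying in the closure of the chamber $\cc$, and let $\Xi$ and $\Lambda_{2j}$ be as in (\ref{eq-classes}). Then in $H^*(\Mb_{g,N})$,
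\begin{equation*}
\sum_{t=0}^{r-1}R_t=\frac{(-1)^g}{\prod_{i=1}^m(1-\mu_i\psi_i)}\ \pi_*\left(\sum_{j}\Lambda_{2j}\frac{\Xi^{2g+m-1-2j}}{(2g+m-1-2j)!}\cap[\Pb(\cc)]\right),
\end{equation*}
where the sum is over $0\leq 2j\leq 2g+m-1$. The integral of either side is $H_g(\mu,\nu)/r!$.
\end{theorem}

\begin{proof}
Write $\pi_\sigma$ for the projection from $\Jb(\sigma,\cc)$. By (\ref{eq-GRR}) and (\ref{eq-first}),
$$\sum_{\sigma\in\Sigma_m}(-1)^{\dim\sigma}\pi_{\sigma*}\left(\hat A(T_\pi)\,e^{\sum x_i\xi_i-|\sigma|s}\right)=e^{\lambda_1/2}\,G_\tau(e^{-s})\prod_{i=1}^m\left(1-e^{-s-\mu_i\psi_i}\right).$$
Take the parts of total degree $g+m-1$. By Proposition \ref{prop-leading}, the right side gives
$$(-1)^g\prod_{i=1}^m(s+\mu_i\psi_i)\sum_t(-1)^tR_t\,s^{-t-1}.$$
Since $\pi_{\sigma*}$ lowers degree by $g$, the left side gives
$$\sum_{\sigma\in\Sigma_m}(-1)^{\dim\sigma}\pi_{\sigma*}\sum_j\Lambda_{2j}\frac{\left(\sum x_i\xi_i-|\sigma|s\right)^{2g+m-1-2j}}{(2g+m-1-2j)!}.$$
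Both are Laurent polynomials in $s$, so we may set $s=-1$. The first becomes $(-1)^{g+m-1}\prod(1-\mu_i\psi_i)\sum_tR_t$. In the second, $\sum x_i\xi_i+|\sigma|=\Xi$. This is the stated identity, and (R3) gives its integral.
\end{proof}

\subsection{Examples}

\begin{example}
Let $\mu=(d)$. Then $\Pb(\cc)$ is a single compactified Jacobian of degree $g-1$. The positive subcurves are the proper subcurves containing $p_1$, so this is Esteves' space of $p_1$-quasistable sheaves \cite{Es}. By Proposition \ref{prop-DR} and (\ref{eq-GRR}), the pushforward in Theorem \ref{thm-main} is $(-1)^g\DR_g(x)$. The theorem becomes
$$H_g((d),\nu)=r!\,d^{r-1}\int\DR_g(x)\,\psi_1^{r-1}.$$
This agrees with the one part formula of \cite{GJV} and the value of the integral in \cite[Theorem 1]{BSSZ}.
\end{example}

\begin{example}
Let $g=0$ and $m=n=2$, the first case with walls. Both components of $\Pb(\cc)$ are isomorphic to $\Mb_{0,4}$, but they have different universal line bundles. Each singular curve has one component $W$ not containing $p_1$, with markings $\{3,4\}$, $\{2,3\}$ or $\{2,4\}$. Write $F$ as a power of $\mathcal{O}(p_1)$ twisted by these components. This gives
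$$\int\sum x_i\xi_i=-\mu_1\deg F-\sum_Wx(W)\deg F|_W.$$

For the open segment, $\chi(F)=1$ and $\deg F=0$. The degree is $-1$ on $\{3,4\}$ and $0$ on the other two, so the integral is $-d$. For the origin, $\chi(F)=0$ and $\deg F=-1$. The degree on $W$ is $0$ if $W$ is positive and $-1$ otherwise, so the integral is $-\mu_2-\sum_j\max(\nu_j-\mu_2,0)$.

The numerator in Theorem \ref{thm-main} is just $\Xi$. The segment contributes $\mu_1+\mu_2-d=0$, and the origin is counted with sign $-1$. Therefore
$$\tfrac12H_0(\mu,\nu)=\mu_2+\sum_{j}\max(\nu_j-\mu_2,0)=\max(\mu_1,\mu_2,\nu_1,\nu_2).$$
This is the leading coefficient of the $2+2$ point series in \cite{Joh}.
\end{example}

\section{Consequences} \label{sec-consequences}

Section \ref{sec-poly} proves Corollary \ref{cor-poly}, Section \ref{sec-walls} describes what happens at a wall, and Section \ref{sec-nogo} proves Proposition \ref{prop-nogo}.

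\subsection{Polynomiality} \label{sec-poly}

\subsubsection{}
The space $\Pb(\cc)$ and the classes $\xi_i$, $\psi_i$ and $\Lambda_{2j}$ do not change as $(\mu,\nu)$ moves in the closure of $\cc$. So Theorem \ref{thm-main} expresses each $R_t$ as a polynomial in $x$.

The class $R_t$ comes from the part of the integrand of degree $2g+t$. Each $\xi_i$ or $\psi_i$ in the integrand is multiplied by one entry of $x$. Hence the term containing $\Lambda_{2j}$ is homogeneous in $x$, of degree $2g+t-2j$. For $t=r-1$ this degree is $4g-3+N-2j$.

Now put $x=0$ in (\ref{eq-GRR}) and Proposition \ref{prop-DR}. We find that $\pi_*\Lambda_{2j}=0$ for $j<g$, and $\pi_*\Lambda_{2g}=\lambda_g$. This proves Corollary \ref{cor-poly}.

\subsubsection{}
When $m\leq2$, only $j\leq g$ occurs in Theorem \ref{thm-main}, which gives the lower degree bound $2g-3+N$. For larger $m$ the implication runs the other way. The lower bound of \cite{Joh} shows that each term with $j>g$ integrates to zero. So in all cases the formula for $H_g(\mu,\nu)$ needs only $\Lambda_0,\Lambda_2,\dots,\Lambda_{2g}$, as the conjectures predicted.

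\subsection{Wall Crossing} \label{sec-walls}

Let $\cc_1$ and $\cc_2$ be adjacent along the wall $\sum_{i\in I}\mu_i=\sum_{j\in J}\nu_j$. The only subcurves whose positivity changes are those carrying exactly the markings given by $I$ and $J$, and their complements. Positivity of $W$ matters only when $\chi_F(W)=\kappa(W)$. So $\Jb(\sigma,\cc_1)=\Jb(\sigma,\cc_2)$ unless $\sum_{i\in I}\kappa_i$ is an integer on $\sigma$.

When it is an integer, the two spaces are birational. The sheaves removed on crossing the wall are extensions whose quotient is supported on the side that becomes positive. The sheaves added are extensions in the opposite direction.

Every wall is seen in this way. Take $\sigma=\{0\}$ and a curve with two components meeting at one node. A stable sheaf has $\chi_F=1$ on the positive component and $\chi_F=0$ on the other. Hence the open substack $\fJ(\{0\},\cc)$ determines $\cc$, and the chambers of polynomiality are exactly the chambers of this family of stability conditions.

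\subsection{The original formula in genus one} \label{sec-nogo}

The one part formula of \cite{GJV} gives $H_1((d),(d))=(d^3-d)/12$. So (\ref{eq-GJV}) requires $\int\psi_1^2=1/24$ on $\Pb_{1,1}$.

Let $X$ be an irreducible proper Deligne--Mumford stack containing the universal Picard variety $\Pic_{1,1}$ as an open substack. Let $L$ be a line bundle on $X$ whose restriction to $\Pic_{1,1}$ is pulled back from $\mathcal{M}_{1,1}$. We show that $\int_Xc_1(L)^2\leq0$.

Choose a smooth connected projective surface $X'$ with a generically finite surjection to $X$, such that the $j$-invariant extends to a morphism $j:X'\to\proj^1$. The preimage of $\Pic_{1,1}$ in $X'$ is proper over the affine $j$-line and dense in $j^{-1}(\mathbb{A}^1)$, so it equals $j^{-1}(\mathbb{A}^1)$. Therefore $L$ has degree zero on a general fiber of $j$. The class of this fiber is numerically nonzero and has square zero. If $c_1(L)^2$ were positive, the Hodge index theorem would force that square to be negative. This proves Proposition \ref{prop-nogo}.

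The classes $\xi_i$ in Theorem \ref{thm-main} are not pulled back from the moduli space of curves, so this obstruction does not apply to them.

\end{document}
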